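\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\per}{per}
\newcommand{\C}{\mathbf{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\bJ}{\mathbf{J}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cO}{\mathcal{O}}
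\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\Nm}{\mathrm{N}}
\newcommand{\Hc}{H_{\rm c}}
\newcommand{\ol}{\overline}
\newcommand{\wt}{\widetilde}

\begin{document}
\title{Wild Carayol representations, additive polynomials\\ and a non-abelian norm formula}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the irreducible representations of the Weil group of an arbitrary non-archimedean local field whose dimension is divisible by the residue characteristic and prime to the Swan conductor. We realize each of them in an affinoid with good reduction in the Lubin--Tate tower, and describe the reduction by an additive polynomial. From this we obtain a closed formula for the local Langlands correspondence for these representations.
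\end{abstract}

\section{Introduction}
Throughout, $F$ is a non-archimedean local field of either characteristic, whose residue field has $q$ elements and characteristic $p$. We fix a prime $\ell\neq p$ and identify $\ol{\mathbb{Q}}_\ell$ with $\mathbb{C}$. Let $\sigma$ be an irreducible smooth representation of the Weil group $W_F$, of dimension $n$ and Swan conductor $m$. We assume
\begin{equation}\label{hyp}
p\mid n,\qquad \gcd(m,n)=1,
\end{equation}
and call $\sigma$ a \emph{wild Carayol representation}. Every primitive representation of dimension $>1$ with Swan conductor prime to $p$ is of this kind. Let $\pi$ be the supercuspidal representation of $\mathrm{GL}_n(F)$ with Langlands parameter $\sigma$. Let $D$ be the central division algebra over $F$ of invariant $1/n$, and $\rho$ the Jacquet--Langlands transfer of $\pi$ to $D^\times$. Carayol \cite{Ca} constructed such $\pi$ and $\rho$ explicitly. The problem is to recover $\sigma$ from them.

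Our answer uses a norm with values in $D$. Let $K/F$ be a totally ramified separable extension of degree $dn$, and $\gamma$ a uniformizer of $K$. Let $S$ be a simple right $D\otimes_FK$-module, so that $\dim_KS=n$. For $0\neq\lambda\in S$, the vectors $\lambda,\gamma\lambda,\dots,\gamma^{d-1}\lambda$ form a $D$-basis of $S$. We write
\[
\gamma^d\lambda+\sum_{i=0}^{d-1}\gamma^i\lambda P_i=0\quad(P_i\in D),\qquad \Nm_\lambda(\gamma):=(-1)^dP_0 .
\]
Then $\Nm_\lambda(\gamma)$ is a uniformizer of $D$, which depends only on the line $K\lambda\in\PP(S)$. The $\cO_D$-stable $\cO_K$-lattices in $S$ are all homothetic. Let $d\lambda$ be the probability measure on $\PP(S)$ invariant under their stabilizer in $\mathrm{GL}_K(S)$.

\begin{theorem}\label{main1}
There exist a finite extension $M/F$ and a rational number $r$ with $0<r<m/2$ which have the following property. Let $K$ and $\gamma$ be as above, with $M\subset KF^{\rm ur}$. Then
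\[
\Tr\sigma(w)=q^{\,d\left(r+\frac{(n-2)m}{2}\right)-\frac{(n-1)m}{2}}\int_{\PP(S)}\Tr\rho\bigl(\Nm_\lambda(\gamma)\bigr)\,d\lambda
\]
for every geometric Frobenius element $w\in W_K$. If $\sigma$ is primitive, then $r=m/(n+1)$.
\end{theorem}

Every geometric Frobenius element of $W_F$ lies in $W_K$ for some such $K$. The traces of these elements determine $\sigma$, because $\sigma$ is irreducible on the inertia group. The integral is a finite average of values of the character of the type of $\pi$ (Lemma \ref{mackey}). Thus Theorem \ref{main1} gives the Langlands parameter of $\pi$ with no undetermined twist. The analogous formula for $n=1$ is $\sigma(w)=\rho(\Nm_{K/F}(\gamma))$, which is Neukirch's definition of the reciprocity map \cite{Ne}.

The formula comes from geometry. Let $\cM$ be the Lubin--Tate space of height $n$ at infinite level, over a completed algebraic closure $\C$ of $F$. We write $\pi=\text{c-}\Ind_{\bJ}^{\mathrm{GL}_n(F)}\Lambda$ as in \S\ref{types}, and let $J$ be the maximal compact subgroup of $\bJ$.

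\begin{theorem}\label{main2}
There exist an open normal subgroup $U\subset J$, an open subgroup $\bJ_D\subset D^\times$, a totally ramified extension $L/F$ and a $J$-stable open affinoid $\cX\subset\cM/U$ with good reduction $\ol\cX$, such that the following hold.
\begin{itemize}
\item[{\rm (1)}] The group $\bJ_D\times W_L$ acts naturally on $(\Hc^{n-1}(\ol\cX,\ol{\mathbb{Q}}_\ell)\otimes\Lambda)^J$, and
\[
\Ind_{\bJ_D\times W_L}^{D^\times\times W_F}\bigl(\Hc^{n-1}(\ol\cX,\ol{\mathbb{Q}}_\ell)\otimes\Lambda\bigr)^J\simeq\rho\otimes\sigma\bigl(\tfrac{1-n}{2}\bigr).
\]
\item[{\rm (2)}] If $p\neq2$, each connected component of $\ol\cX$ is defined by
\[
a^p-a=xR(x)+Q(\mu_2,\dots,\mu_{n-1}),
\]
where $R$ is an additive polynomial of degree $n/[L:F]$ and $Q$ is the polynomial \eqref{Qdef}. If $p=2$, it is defined either by such an equation, or by the Witt vector equation $(a_0^2,a_1^2)-(a_0,a_1)=(x,\,xR(x)+Q)$ with an additive polynomial $R$.
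\end{itemize}
\end{theorem}

We recall earlier work. Bushnell and Henniart \cite{BH3} reduce the explicit local Langlands correspondence, up to a tame character, to totally wild representations. Those satisfying \eqref{hyp} form the first layer in the hierarchy of totally wild types. The case $n=p$ goes back to Kutzko \cite{Ku} and M{\oe}glin \cite{Mo}, and the preprints \cite{G3,G4} give local constructions for $n=3,4$. The case $m=1$ is settled in \cite{BH2} and \cite{IT2}. For general $m$ and $n=p^e$, the ramification structure of $\sigma$ is determined in \cite{BH4}.

Affinoids realizing essentially tame representations are constructed in \cite{We}, \cite{BW}, \cite{To} and \cite{On}. In the wild case, Imai and Tsushima \cite{IT1} treat $m=1$, where $R$ is a monomial. They locate their affinoid by using the Langlands parameter, which was already known. Tsushima \cite{Ts} attaches a Weil representation to the curve $C_R\colon a^p-a=xR(x)$ of \cite{GV} when $F$ is sufficiently ramified, and expects further curves $C_R$ to be related to affinoids in Lubin--Tate spaces. His representations of dimension $>1$ satisfy \eqref{hyp}, so both theorems apply to them. Conversely, for odd $p$ and any $F$, every primitive representation satisfying \eqref{hyp} comes from a curve $C_R$ (Corollary \ref{prim}).

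As proposed by Mieda \cite{Mi}, we use non-abelian Lubin--Tate theory to identify the cohomology of the reduction. Hence our proofs are not purely local. We do not treat $\gcd(m,n)>1$. We give no bound for $M$, and no formula for the coefficients of $R$.

The paper is arranged as follows. In \S\ref{sec2}, we prove two facts on rank one local systems on curves. The first one lets us find the affinoid without knowing $\sigma$. In \S\ref{sec3}, we show that the period map on $\cM/\bJ$ has a section over an explicit tube. In \S\ref{sec4}, we compute the local system defined by $\Lambda$ on this tube and prove Theorem \ref{main2}. In \S\ref{sec5}, we show that a Frobenius element acts on the fibers of the period map through $\Nm_\lambda(\gamma)$, and prove Theorem \ref{main1}.

\subsection*{Notation}
The valuation $v$ on $\C$ is normalized by $v(F^\times)=n\mathbb{Z}$. The residue field of $\C$ is $\F$, and $\varpi$ is a uniformizer of $F$. For a finite extension $K/F$, we write $\breve K$ for the completion of $KF^{\rm ur}$, and $P_K\subset I_K$ for the wild inertia and inertia groups.

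In a valued group, $O(t)$ denotes an element of valuation $\geq t$, and $O(t+)$ one of valuation $>t$. The \emph{leading term} of an element $O(t)$ is its class modulo $O(t+)$, which may be zero. Radii are measured by valuations: the closed disc of radius $t$ around $x_0$ is $\{v(x-x_0)\geq t\}$.

A local system on an affinoid with good reduction is \emph{unramified} if it extends to the smooth formal model. A bar denotes reduction. We fix a non-trivial character $\psi$ of $\F_p$, and a character $\psi_F$ of $F$ whose restriction to $\cO_F$ is inflated from $\psi\circ\Tr_{\F_q/\F_p}$. The sheaf $\cL_\psi(g)$ is obtained from the torsor $\zeta-\zeta^q=g$ by $\psi\circ\Tr_{\F_q/\F_p}$.

\section{Rank one local systems on curves}\label{sec2}
\subsection{Critical discs}
Let $Z$ be a connected finite unramified covering of the closed unit disc over $\C$ with coordinate $x$. Each residue class of $Z$ is an open disc with coordinate $x$. Let $\cL$ be a rank one local system of finite order on $Z$. For $z\in Z(\C)$, let $r(z)\geq0$ be the radius of the largest open disc around $z$ on which $\cL$ is trivial. The next proposition is a variant of the harmonicity properties of conductors in \cite{Ra} and \cite{CTT}.

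\begin{proposition}\label{disc}
Assume that $r(z)$ equals a constant $r_\infty>0$ outside finitely many residue classes.
\begin{itemize}
\item[{\rm (1)}] We have $r(z)\in\mathbb{Q}_{>0}$ for all $z$. On the closed disc $B_z$ of radius $r(z)$ around $z$, the local system $\cL$ is unramified with non-trivial reduction. The discs $B_z$ partition $Z(\C)$.
\item[{\rm (2)}] For such a disc $B$, choose $z_B\in B$ and put $h_B:=\dim\Hc^1(\ol B,\ol\cL)$. Only finitely many $h_B$ are non-zero. If $z$ lies in a residue class $\Omega$, then
\[
r(z)=r_\infty-\sum_{B\subset\Omega}h_B\min\{v(x(z)-x(z_B)),\,r(z_B)\}.
\]
\end{itemize}
\end{proposition}

We call $B$ \emph{critical} if $h_B>0$. The Swan conductor of $\ol\cL$ at $\infty$ is $h_B+1$.

\begin{proof}
Cyclic coverings of degree prime to $p$ split over discs. Hence we may assume that $\cL$ is given by a faithful character of the group $\Gamma$ of a connected cyclic covering $\phi\colon Y\to Z$ of $p$-power degree. Let $\varsigma\in\Gamma$ have order $p$. For a local coordinate $T$ on $Y$, we put
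\[
g_T:=(\varsigma T-T)\,dx/dT .
\]
Suppose that a component $O$ of the inverse image of an open disc is a $\varsigma$-stable open disc with coordinate $T$. Both factors of $g_T$ have no zero on $O$, so they have constant valuation. Every non-trivial element of $\Gamma$ has $\varsigma$ as a power. Hence the maximal open subdiscs of $O$ on which $\phi$ is injective have radius $v(\varsigma T-T)$, and
\begin{equation}\label{rg}
r\circ\phi=v(g_T)\quad\text{on }O.
\end{equation}
The element $\varsigma$ acts by a non-trivial translation on the reduction of a closed subdisc of that radius. Thus, for $z\in\phi(O)$, the assertions on $r(z)$ and $B_z$ hold, with $h_{B_z}=0$.

We view $Y$ and $Z$ as Berkovich curves. By semistable reduction, $Z$ has a skeleton $\Sigma$ whose inverse image is a skeleton of $Y$. It is a finite tree, rooted at the Shilov point. Call an edge \emph{ramified} if $\varsigma$ stabilizes the annuli above it. Then $v(\varsigma T/T-1)>0$ for a coordinate $T$ of such an annulus, so \eqref{rg} holds on all its maximal open discs. Call a vertex \emph{ramified} if $\varsigma$ fixes the points above it and acts trivially on their residue curves. Then the adjacent edges are ramified, and \eqref{rg} holds on the open discs attached above the vertex.

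At any other vertex the covering is generically \'etale on the reduction. By purity of the branch locus, it is unramified over the closed disc defined by the vertex, or over $Z$ if the vertex is the root. Hence the root is ramified, since $r_\infty>0$. Let $\Sigma'$ be the subtree reached from the root through ramified edges. Each vertex of $\Sigma'$ which is not ramified is a leaf. The points above it are fixed by $\varsigma$, so it defines one of the discs $B$. Every point outside these finitely many discs is covered by \eqref{rg}. This proves (1) and the finiteness in (2).

By \eqref{rg}, we may regard $r$ as a function on $\Sigma'$ which is affine on edges. Let $\eta$ lie above a vertex. For each branch $b$ at $\eta$, choose a function $T_b$ near $\eta$ whose reduction is a uniformizer at $b$.

Assume that the vertex is ramified. Taylor's formula gives $g_{T_b}/g_{T_{b'}}=1+O(0+)$ at $\eta$. Hence $r$ is continuous at the vertex, and the slopes of $r\circ\phi$ at $\eta$ are the orders of a single rational function on the residue curve. If the vertex is not the root, this curve is complete. Then the outgoing slopes of $r$ add up to $0$.

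Assume that the vertex is not ramified, and defines the disc $B$. Let $\Gamma_B$ be the stabilizer of $\eta$, and $b$ the branch above $\infty$. Put $i(\gamma):=\mathrm{ord}_b(\gamma\ol T_b-\ol T_b)$ for $1\neq\gamma\in\Gamma_B$. Then $g_{T_b}$ has valuation $r(z_B)$ at $\eta$. By the conductor formula, its leading term has order
\[
i(\varsigma)+\sum_{\gamma\neq1}i(\gamma)-2|\Gamma_B|=|\Gamma_B|\,h_B
\]
at $b$. Hence $r$ has slope $h_B$ towards the root.

It follows that the difference of the two sides in (2) is harmonic at every vertex of $\Sigma'$ in $\Omega$. It vanishes at the root, so it is zero.
\end{proof}

\subsection{Local systems with many translations}
For local systems of order $p$, the following lemma is due to Lehr and Matignon \cite{LM}.

\begin{lemma}\label{big}
Let $h$ be a power of $p$. Let $\mathcal N$ be a rank one local system of finite order on $\mathbb{A}^1_\F$ with Swan conductor $h+1$. Assume that its isomorphism class is invariant under at least $h^2$ translations. Then, after an affine change of coordinate, one of the following holds with an additive polynomial $R$.
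\begin{itemize}
\item[{\rm (1)}] We have $\mathcal N\simeq\cL_\psi(xR(x))$ and $\deg R=h$.
\item[{\rm (2)}] We have $p=2$, and $\mathcal N$ is of order $4$ and attached to the Witt vector $(x,xR(x))$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $W:=W(\F)$, with Frobenius $\mathrm{Fr}$. By Artin--Schreier--Witt theory,
\[
H^1(\mathbb{A}^1_\F,\mathbb{Q}_p/\mathbb{Z}_p)=\bigoplus_{p\nmid j}(W[1/p]/W)\,[x]^j,
\]
where $\mathrm{Fr}(c)[x]^{pj}$ is identified with $c[x]^j$. We can write the class of $\mathcal N$ as $\sum_ic_i[x]^i$, where the indices have distinct prime-to-$p$ parts and each $ic_i$ has order $p$. The largest index is the Swan conductor $h+1$ (\cite{Br}).

We have $[x+y]^i\equiv([x]+[y])^i\bmod pi$. Hence translation by $y$ changes the class by $\sum_{0<j<i}\binom ijc_i[y]^{i-j}[x]^j$. Fix $j>1$ prime to $p$. The component of this sum at $[x]^j$ is
\[
\sum_{jp^a<i}\mathrm{Fr}^{-a}\Bigl(\binom{i}{jp^a}c_i\Bigr)[y]^{i/p^a-j}.
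\]
The exponents are distinct, are less than $h$, and lie in $(p/h)\mathbb{Z}$. Suppose that some coefficient is non-zero. Multiplying by a power of $p$, we obtain a non-zero polynomial over $\F$ in $y^{p/h}$ of degree $<h^2$ with $h^2$ zeros. This is impossible.

Thus $\binom ijc_i=0$ whenever $0<j<i$ and $j$ is not a power of $p$. Taking $j=i-1$, we see that $i-1$ is a power of $p$ for each index $i>1$. Then $c_i$ has order $p$, except when $i=p=2$. Finally, the component at $[x]$ of the above difference takes all values killed by $p$ as $y$ varies, so a translation removes the linear term.
\end{proof}

\section{Types and the Lubin--Tate space}\label{sec3}
\subsection{Types}\label{types}
We recall the description of $\pi$ from \cite{Ca} and \cite{BK}. There is a totally ramified extension $E=F[\beta]$ of degree $n$ with $v(\beta)=-m$. We take a uniformizer $u\in\beta^{\mathbb{Z}}\varpi^{\mathbb{Z}}$ of $E$, with minimal polynomial $f$. The leading term of $\beta$ is $\beta_0u^{-m}$ with $\beta_0\in\F_q^\times$. Let $A:=\End_F(E)$ and $G:=A^\times$.

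For a valued $F$-algebra $\mathcal R$, we give $E\otimes\mathcal R$ the valuation for which $1,u,\dots,u^{n-1}$ is an orthogonal basis. Linear maps get the operator valuation. For $a\in A\otimes\mathcal R$, we have
\begin{equation}\label{comm}
a\in E\otimes\mathcal R+O(t)\iff[u,a]=O(t+1)\iff[\beta,a]=O(t-m).
\end{equation}
Indeed, the third condition implies the second by the choice of $u$, and the second gives $a=a(1)+O(t)$.

Let $U^0\subset G$ be the Iwahori subgroup of isometries. For $t>0$, let $U^t$ and $U^{t+}$ consist of the elements $1+O(t)$ and $1+O(t+)$, respectively. We put
\[
\bJ:=E^\times U^{m/2}\supset J:=\cO_E^\times U^{m/2}\supset H:=\cO_E^\times U^{m/2+}.
\]
Then $\pi=\text{c-}\Ind_\bJ^G\Lambda$, where $\Lambda|_H$ is a multiple of a character $\theta$ and $\Ind_H^J\theta\simeq(\Lambda|_J)^{\oplus\dim\Lambda}$. We have $\dim\Lambda=1$ for odd $m$, and $\dim\Lambda=q^{(n-1)/2}$ for even $m$. Moreover,
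\begin{equation}\label{theta}
\theta(1+x)=\psi_F(\tr\beta x)
\end{equation}
for $x=O(m/2+)$. Both theorems are invariant under unramified twists, so we assume that $\Lambda$ has finite image.

Define a lattice $\mathfrak L$ by $1+\mathfrak L=H\cap U^{m/2}$. We may assume that \eqref{theta} holds for all $x\in\mathfrak L$. Indeed, $v(\tr\beta xx')>0$ for $x,x'\in\mathfrak L$, since $p\mid n$. Hence $x\mapsto\theta(1+x)$ is additive on $\mathfrak L$, and is given by some $\beta'=\beta+O(-m/2)$. Replacing $\beta$ by $\beta'$ changes none of $\bJ$, $J$, $H$ and $\mathfrak L$.

Let $\varphi$ be the Frobenius of $\breve F$, and put $\varphi_D(a):=u^{-1}\varphi(a)u$ for $a\in A\otimes\breve F$. We identify $D$ with the fixed ring of $\varphi_D$. It contains $E$. We put
\[
\bJ_D:=\{a\in D^\times\mid[u,a]=O(v(a)+1+m/2)\}=E^\times\bigl(1+\mathfrak p_D^{\lceil m/2\rceil}\bigr).
\]
The Jacquet--Langlands correspondence preserves formal degrees, so that (\cite{Ca})
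\begin{equation}\label{dim}
\dim\rho=[D^\times:\bJ_D]\dim\Lambda=\frac{q^n-1}{q-1}\,q^{(n-1)(m-1)/2}.
\end{equation}

\subsection{The Lubin--Tate space}
Let $(\mathcal R,\mathcal R^+)$ be affinoid perfectoid over $\C$. Let $\mathbf A:=W_{\cO_F}(\mathcal R^{\flat+})\subset\bB$ be the period rings of \cite{FF} and \cite[\S II.1]{FS}, with Frobenius $\varphi$ and untilt map $\vartheta\colon\bB\to\mathcal R$. If $\mathcal R$ is a field, we have the valuations
\[
v_c\Bigl(\sum[x_i]\varpi^i\Bigr):=\inf_i\,(cv(x_i)+ni)\quad(c>0),\qquad v:=v_1 .
\]
They satisfy $v_c(\varphi x)=v_{qc}(x)$ and $v(\vartheta x)\geq v(x)$. For general $\mathcal R$, inequalities are to be read at all geometric points of rank one, and normalized leading terms are sections of $\cO^+$ modulo topologically nilpotent elements. We write our computations at such a point.

Let $\mathbf E:=(E\otimes\bB)^{\varphi=u}$. The map
\[
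a\mapsto\be(a):=\sum_{i\in\mathbb{Z}}u^{-i}[a^{q^i}]
\]
is a bijection from the topologically nilpotent elements of $\mathcal R^\flat$ onto $\mathbf E$ (\cite[Proposition II.2.2]{FS}). Put $\nu:=1/(q-1)$. The number $v(\be(a))=\min_i(q^iv(a)-i)$ increases strictly with $v(a)$, and equals $\nu$ when $v(a)=\nu$. For an integer $j$, the minimum is attained at $i=-j,\,1-j$ if it equals $\nu+j$. It is attained only at $i=-j$ if it lies strictly between $\nu+j$ and $\nu+j+1$.

By \cite[\S2]{We} and \cite[Theorem 6.4.1]{SW}, the space $\cM$ classifies the elements $X\in A\otimes\bB$ such that
\[
\varphi(X)=uX,\qquad\vartheta(\det X)=0,\qquad\det X\neq0\ \text{at every point}.
\]
The matrix $\vartheta(X)$ has corank one. The Gross--Hopkins period $\per(X)$ is the line of $F$-linear forms $\lambda\colon E\to\mathcal R$ with $\lambda\,\vartheta(X)=0$. The group $G$ acts by right multiplication, and $\per\colon\cM\to\PP^{n-1}$ is a pro-\'etale $G$-torsor. The group $D^\times$ acts by left multiplication. An element $w\in W_F$ inducing $\varphi^j$ on $\breve F$ acts by
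\[
w*X:=u^{-j}w(X),\qquad w*\lambda:=w(\lambda)u^j .
\]
Let $\cV:=\cM\times^\bJ\Lambda$, a local system on the rigid space $\cM/\bJ$. Non-abelian Lubin--Tate theory (\cite{HT}, \cite{Bo}) and Frobenius reciprocity give an isomorphism
\begin{equation}\label{NALT}
\Hc^{n-1}(\cM/\bJ,\cV)\simeq\rho\otimes\sigma\bigl(\tfrac{1-n}{2}\bigr)
\end{equation}
of $D^\times\times W_F$-representations. Here uniformizers correspond to geometric Frobenius elements, and these act on the twist by $q^{(n-1)/2}$.

\begin{lemma}\label{log}
Let $\lambda$ be a linear form with $v(\lambda(u^i))=i$ for all $i$. Every $c\in\mathcal R$ equals $\lambda\vartheta(x)$ for some $x\in\mathbf E$ with $v(x)\geq v(c)$. The kernel of $\lambda\vartheta$ on $\mathbf E$ contains an element of valuation $\nu$.
\end{lemma}
\begin{proof}
Let $\nu+j\leq v(c)\leq\nu+j+1$. In the equation $\lambda\vartheta(\be(a))=c$, we keep only the terms with $|i+j|\leq1$. By its Newton polygon, the resulting polynomial equation has a solution with $v(\be(a))=v(c)$. The omitted terms are $O(v(c)+1/2)$. We iterate and sum. For the second claim, take $a\neq0$ for which the terms $i=0,1$ cancel, and correct $\be(a)$ by the first claim.
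\end{proof}

\subsection{A section of the period map}
For $X\in A\otimes\bB$, we put
\[
\|X\|_c:=\min\{v_c(X),\ v_c([u,X])-1-m/2\}.
\]
We have $\|XX'\|_c\geq\|X\|_c+\|X'\|_c$.

\begin{definition}
Let $\cU\subset\cM$ be the quasi-compact open subspace defined by $\|X\|_1\geq\nu$ and $v(\det X)=n\nu$. Let $\cT\subset\PP^{n-1}$ consist of the $\lambda$ such that $\lambda u=y\lambda+O(v(\lambda)+1+m/2)$ for some scalar $y$.
\end{definition}

On $\cT$, we normalize $\lambda(1)=1$ and take $y=\lambda(u)$. Evaluating on the $u^i$, we see that $\cT$ is the affinoid
\begin{equation}\label{tube}
v(f(y))\geq n+m/2,\qquad\lambda(u^i)=y^i+O(i+m/2)\quad(2\leq i<n).
\end{equation}
Let $\cD\subset\cT$ be the curve on which $\lambda(u^i)=y^i$ for $0\leq i<n$. Each connected component of $\cD$ is a closed disc in the $y$-line, which $f$ maps onto the disc of radius $n+m/2$ around $0$. Since $p\mid n$, we have $f(y+O(1+m/2))=f(y)+O(n+m/2+)$. Hence the radius of each component lies strictly between $1$ and $1+m/2$.

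\begin{proposition}\label{section}
\begin{itemize}
\item[{\rm (1)}] The period map induces an isomorphism $\cU/J\xrightarrow{\sim}\cT$.
\item[{\rm (2)}] The resulting open subspace $\cT\subset\cM/\bJ$ is stable under $\bJ_D\times W_F$. Its translates by $D^\times/\bJ_D$ are disjoint.
\end{itemize}
\end{proposition}
\begin{proof}
Let $X\in\cU$ and $X(1)=\be(a_0)$. By \eqref{comm}, we have $X=\be(a_0)+O(\nu+m/2)$ and $v(a_0)=\nu$. The leading term $a_0(1+a_0^{q-1}u^{-1})$ of $X$ is not a zero divisor. Hence multiplication by $X$ on either side raises valuations by exactly $\nu$.

We show (1). The leading term of $u$ is a cyclic matrix, so the leading term of $\vartheta(X)$ has corank one. For $\lambda=\per(X)$ with $v(\lambda)=0$, we have $\lambda u\,\vartheta(X)=\lambda\,\vartheta([u,X])=O(\nu+1+m/2)$. Thus $\lambda\in\cT$.

Conversely, let $\lambda\in\cT$. Take $x_0\in\Ker\lambda\vartheta$ of valuation $\nu$. By Lemma \ref{log}, we find successively $x_i\in\Ker\lambda\vartheta$ with $x_i=ux_{i-1}+O(\nu+i+m/2)$. Then $X(u^i):=x_i$ $(0\leq i<n)$ defines a point of $\cU$ over $\lambda$. For $g\in G$, the identity $[u,Xg]=[u,X]g+X[u,g]$ shows that $Xg\in\cU$ if and only if $g\in J$. Hence $\cU/J\to\cT$ is a bijective \'etale morphism of quasi-compact separated rigid spaces, and so an isomorphism.

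We show (2). The space $\cU$ is stable under $X\mapsto w(X)$ for $w\in W_F$, and under $X\mapsto aXu^{-v(a)}$ for $a\in\bJ_D$. If $aX\in\cU\bJ$ with $a\in D^\times$, then $[u,aX]=[u,a]X+a[u,X]$ shows that $a\in\bJ_D$.
\end{proof}

\section{Affinoids and their reductions}\label{sec4}
Let $\wt\cT:=\cU/H$, which is a $J/H$-covering of $\cT$. Let $\wt\cD$ be the inverse image of $\cD$. The character $\theta$ defines a rank one local system $\cL$ on $\wt\cT$. Its isomorphism class is invariant under $J/H$, and its direct image on $\cT$ is $\cV^{\oplus\dim\Lambda}$.

\subsection{Comparison of nearby fibers}
We work over one connected component of $\cT$. We choose $\omega\in\C$ with $y=\omega+O(1+)$ on it, and a square root of $\omega$. We write leading terms in the basis $(u/\omega)^i$, $i\in\mathbb{Z}/n$. Let $s$ be the leading term of $u/\omega$. After applying $\vartheta$, it is the cyclic shift $(s\mu)_i=\mu_{i-1}$, and $s^T=s^{-1}$. Let $\one$ be the column vector $(1,\dots,1)^T$.

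Let $X\in\cU$, $X(1)=\be(a_0)$ and $\lambda=\per(X)$. Then $a_0^{q-1}$ has leading term $-\omega$. Hence $X$ and $\lambda$ have leading terms $a_0(1-s^{-1})$ and $\one^T$.

Put $l:=\lfloor m/2\rfloor$. Let $\Delta=O(\nu+m/2)$ satisfy $\varphi(\Delta)=u\Delta$. Its columns lie in $\mathbf E$. Hence its leading term is $a_0\omega^{m/2}\ol\Delta$, where
\[
\ol\Delta=\begin{cases}s^l\diag(\alpha)&\text{if $m$ is odd},\\ s^l\diag(\alpha)-s^{l-1}\diag(\alpha^q)&\text{if $m$ is even}\end{cases}
\]
for a vector $\alpha$. We call $\alpha$ the \emph{symbol} of $\Delta$. We put $\wp(\alpha):=\alpha$ for odd $m$ and $\wp(\alpha):=\alpha-\alpha^q$ for even $m$, entrywise. Then $\one^T\ol\Delta=\wp(\alpha)^T$.

Let $\alpha^X$ be the symbol of $\Delta_X:=X-\be(a_0)$. Let $\omega^{1+m/2}\chi^T$ be the leading term of $\lambda u-y\lambda$. The identity $(\lambda u-y\lambda)\vartheta(X)=\lambda\,\vartheta([u,X])$ gives $\chi^T(1-s^{-1})=\wp(\alpha^X)^T(1-s)$. Hence
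\begin{equation}\label{lang}
\wp(\alpha^X)\equiv-s\chi\pmod{\one}.
\end{equation}
If $m$ is odd, then $\wt\cT=\cT$. If $m$ is even, then $J/H\simeq\F_q^n/\F_q\one$ acts on $\alpha^X\bmod\one$ by translation. In this case $\wt\cT\to\cT$ is the unramified Artin--Schreier covering \eqref{lang}.

Let $\ol f$ be the reduction of $f(y)/\omega^{n+m/2}$. On $\cD$, we have $\chi=(0,\dots,0,-\ol f)^T$. Thus $\alpha^X$ is constant on each residue class of $\wt\cD$. Since $p\mid n$, we also have
\begin{equation}\label{sum}
\one^T\ol\Delta_X\one=\ol f\quad\text{on }\wt\cD.
\end{equation}

\begin{proposition}\label{rel}
Let $j_0,j$ be two morphisms from a smooth affinoid to $\wt\cT$. Assume that they lift, pro-\'etale locally, to $X_0,X\in\cU$ such that $\Delta:=X-X_0$ is $O(\nu+m/2)$ and its symbol satisfies $\sum_i\alpha_i=0$. Let $\lambda_0,\lambda$ be the periods. Then $\lambda-\lambda_0$ is $O(m/2)$, and its leading term $\omega^{m/2}\epsilon^T$ satisfies $(1-s)\epsilon=-\wp(\alpha)$. We have
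\[
j^*\cL\simeq j_0^*\cL\otimes\cL_\psi(\mathsf Q),\qquad\mathsf Q:=-\beta_0\,\epsilon^T\bigl(\ol\Delta+(1-s^{-m})\ol\Delta_{X_0}\bigr)\one .
\]
\end{proposition}
\begin{proof}
The claims on $\epsilon$ follow from $(\lambda-\lambda_0)\vartheta(X_0)=-\lambda\,\vartheta(\Delta)$. We put
\[
\Phi_0:=\det X_0,\qquad\Phi:=\tr\bigl(\beta\adj(X_0)\Delta\bigr).
\]
Both lie in $\bB^{\varphi=\varpi'}$, where $\varpi':=\det u$.

The pairs $(X_0,X)$ as in the statement form a torsor under the group of pairs $(g,g(1+x))$ with $g\in H$ and $x\in\mathfrak L$. Such a pair acts by
\begin{equation}\label{act}
(\Phi_0,\Phi)\mapsto\det g\cdot\bigl(\Phi_0,\ \Phi+\tr(\beta x)\Phi_0+O(n\nu+)\bigr).
\end{equation}
To see this, we use $g\beta g^{-1}=\beta+O(-m/2+)$ and $\tr(\beta\adj(X_0)\Delta x)=O(n\nu+)$. The latter is clear if $x=O(m/2+)$. If $x\in E$, the leading term of this trace is a combination of $\sum\alpha_i$ and $\sum\alpha_i^q$, which vanish.

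We compute $\vartheta(\Phi)$, omitting $\vartheta$ from the notation. We have $\adj(X_0)=\kappa\lambda_0$ for a column vector $\kappa$ with $X_0\kappa=0$. The adjugate of $1-s^{-1}$ is $\sum_{i=0}^{n-1}s^{-i}$, so $\kappa$ has leading term $a_0^{n-1}\one$. Using $\lambda_0X_0=\lambda X=0$, we obtain
\[
\Phi=\lambda_0X\beta\kappa=(\lambda_0-\lambda)\bigl(\Delta\beta+[X_0,\beta]\bigr)\kappa .
\]
Hence $\vartheta(\Phi)$ is $O(n\nu)$, with leading term $a_0^n\mathsf Q$.

Put $\be'(b):=\sum_i\varpi'^{-i}[b^{q^i}]$. Then $\Phi_0=\be'(b_0)$, where $b_0$ has leading term $a_0^n$. The kernel of $\vartheta$ on $\bB^{\varphi=\varpi'}$ is $F\Phi_0$. By the argument of Lemma \ref{log}, we can write $\Phi=c\Phi_0+\be'(b)$ with $c\in F$ and $v(b)\geq n\nu$. The reduction $\zeta$ of $b/b_0$ satisfies $\zeta-\zeta^q=\mathsf Q$. The pair $(c,\zeta)$ is well defined modulo the pairs $(c',-\ol{c'})$ with $c'\in\cO_F$.

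Thus $(c,\zeta)$ is a point of the push-out of the torsor $\zeta-\zeta^q=\mathsf Q$ along $\F_q\subset F/\varpi\cO_F$. By \eqref{act}, the pair $(g,g(1+x))$ translates this point by $\tr\beta x$. We apply $\psi_F$ and use \eqref{theta}.
\end{proof}

Let $X_0\in\cU$ and $\lambda=\lambda_0+O(m/2)$. By Lemma \ref{log}, there is $X=X_0+O(\nu+m/2)$ in $\cU$ over $\lambda$. Multiplying by $U^{m/2}$, we can make the symbol of $X-X_0$ any solution of $\wp(\alpha)=-(1-s)\epsilon$. The symbol determines $X$ modulo $U^{m/2+}$. This is how we construct $j$ from $j_0$.

For $\mu=(0,0,\mu_2,\dots,\mu_{n-1})^T$, we put
\begin{equation}\label{Qdef}
Q(\mu):=\begin{cases}\beta_0\,\mu^Ts^l(1-s)\mu&\text{if $m$ is odd},\\ \beta_0\,(\mu-\mu^q)^Ts^{l-1}(1-s)(s\mu-\mu^q)&\text{if $m$ is even}.\end{cases}
\end{equation}

\begin{corollary}\label{split}
\begin{itemize}
\item[{\rm (1)}] On the disc $y=y_0(1+\omega^{m/2}\eta)$, $v(\eta)\geq0$, around a point of $\wt\cD$ above $y_0$, we have $\cL\simeq\cL_\psi\bigl(\beta_0\binom n2\eta^2-\beta_0m\ol f(y_0)\eta\bigr)$.
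\item[{\rm (2)}] Let $B$ be a closed disc in a residue class of $\cD$, and put $\cT_B:=\{\lambda\in\cT\mid y\in B\}$. Each connected component of $\wt\cT$ over $\cT_B$ is the product of a disc $\wt B\subset\wt\cD$ above $B$ and the unit polydisc with coordinates $\mu$. On it,
\[
\cL\simeq\cL|_{\wt B}\boxtimes\mathcal Q,\qquad\mathcal Q:=\cL_\psi\bigl(Q(\mu)+c^T\wp(\mu)\bigr)
\]
with a constant vector $c$.
\end{itemize}
\end{corollary}
\begin{proof}
We show (1). Let $j_0$ be constant. We have $\epsilon_i=i\eta$ and $(1-s)\epsilon=\eta\one$. We take for $\alpha$ a multiple of $\one$; this determines $X$ modulo $1+\mathfrak L$. Then $\ol\Delta\one=-\eta\one$ and $\epsilon^T(1-s^{-m})=m\eta\one^T$. The claim follows from Proposition \ref{rel} and \eqref{sum}.

We show (2). Let $j_0$ be the projection to $\wt B$. We take $\lambda(u^i)=y^i(1+\omega^{m/2}\wp(\mu_i))$ and $\alpha=-(1-s)\mu$. The resulting morphism $j$ to the inverse image of $\cT_B$ is finite \'etale. It is injective, since $(1-s)\mu$ is a multiple of $\one$ only for $\mu=0$. Hence it is an isomorphism onto a component. Every component meets $\wt\cD$, so it arises in this way. We apply Proposition \ref{rel}, noting that $\ol\Delta_{X_0}$ is constant on $\wt B$.
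\end{proof}

\begin{lemma}\label{quad}
The cohomology $\Hc^*(\mathbb{A}_\F^{n-2},\mathcal Q)$ is concentrated in degree $n-2$, and maps isomorphically to $H^*(\mathbb{A}_\F^{n-2},\mathcal Q)$. Its dimension is $1$ for odd $m$, and $q^{n-2}$ for even $m$. A translation takes $\mathcal Q$ to $\cL_\psi(Q)$.
\end{lemma}
\begin{proof}
By \eqref{hyp}, the matrix $\Xi:=(1-s)(1-s^m)$ is a unit multiple of $(1-s)^2$ in $\F[s]/(s^n-1)$. Its left and right kernels are spanned by $\one$ and $(i)_i$. Hence $s^j\Xi$ defines a non-degenerate bilinear form on $\{\mu_0=\mu_1=0\}$ for every $j$.

If $m$ is odd, the polar form of $Q$ is $-\beta_0s^{-l-1}\Xi$. Thus $Q$ is an orthogonal sum of forms $x^2$ (if $p\neq2$) or $xy$ (if $p=2$), and the claims are standard.

If $m$ is even, $\mathcal Q$ is the Artin--Schreier sheaf of a polynomial of degree $q+1$ with leading form $\beta_0(\mu^q)^Ts^{-l}\Xi\mu$. This form defines a smooth projective hypersurface. Hence the claims on cohomology are \cite[Lemme 8.5]{De}. Translation by $\mu'$ twists $\cL_\psi(Q)$ by the sheaf of a linear form. Its coefficient vector is an invertible linear function of $\mu'^q$ plus terms of lower degree, so every linear form occurs.
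\end{proof}

\subsection{Cohomology}
By Corollary \ref{split}(1), the reduction of $\cL$ on a disc of radius $1+m/2$ is the sheaf of a linear function. Here we use that $\binom n2=0$ in $\F$ unless $p=2$. This linear function vanishes for exactly one value of $\ol f$. Hence Proposition \ref{disc} applies to each component of $\wt\cD$. The exceptional value of $\ol f$ is attained on each component, so each component contains a critical disc.

The resulting partition is invariant under $J/H$. It descends to a partition of $\cD(\C)$ into closed discs $B$, with centers $y_B$ and radii $1+r_B$. Let $y$ lie in a component $\cD_0$ of $\cD$ of radius $t_0$. Then the disc $B_y$ containing $y$ satisfies
\begin{equation}\label{radius}
r_{B_y}=\frac m2-\sum_{B\subset\cD_0}h_B\bigl(\min\{v(y-y_B),\,1+r_B\}-t_0\bigr).
\end{equation}
In particular $0<r_B\leq m/2$, and $r_B<m/2$ if $B$ is critical.

The group $\bJ_D$ changes $y$ by $O(1+m/2)$, so it stabilizes each polydisc $\cT_B$. The maps $X\mapsto w(X)$ preserve $\wt\cD$ and $\cL$. Hence $W_F$ permutes the $\cT_B$. By Corollary \ref{split}(2), $\cV$ is unramified on $\cT_B$. We put
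\[
H_B:=\Hc^{n-1}(\ol\cT_B,\ol\cV).
\]
The sheaf $\ol\cL$ on $\ol B$ is totally wild at $\infty$. By Lemma \ref{quad} and the K\"unneth formula, $\Hc^*(\ol\cT_B,\ol\cV)$ is concentrated in degree $n-1$ and maps isomorphically to $H^*(\ol\cT_B,\ol\cV)$. For even $m$, there are $q$ components above $\cT_B$. Thus $\dim H_B=h_B\dim\Lambda$ for both parities.

\begin{proposition}\label{coh}
The group $W_F$ permutes the critical discs transitively. Let $B$ be one of them and $W_L$ the stabilizer of $\cT_B$. Then $H_B\simeq\Lambda_D\otimes\tau(\frac{1-n}2)$ as $\bJ_D\times W_L$-representations, where
\[
\rho\simeq\Ind_{\bJ_D}^{D^\times}\Lambda_D,\quad\sigma\simeq\Ind_{W_L}^{W_F}\tau,\quad\dim\Lambda_D=\dim\Lambda,\quad\dim\tau=h_B .
\]
\end{proposition}
\begin{proof}
We use \cite[Theorem 2.8]{Mi}: if $\mathcal Y$ is an open affinoid with good reduction in a separated taut rigid space $\mathcal Z$, then a subspace of $\Hc^i(\ol{\mathcal Y})$ which injects into $H^i(\ol{\mathcal Y})$ also injects into $\Hc^i(\mathcal Z)$ by the specialization map. We apply this to the disjoint union of the $D^\times/\bJ_D$-translates of the critical $\cT_B$, after passing to a finite level which trivializes $\cV$. We obtain an equivariant injection
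\[
\Ind_{\bJ_D}^{D^\times}\bigoplus_BH_B\hookrightarrow\Hc^{n-1}(\cM/\bJ,\cV).
\]
The source is non-zero, and the target is irreducible by \eqref{NALT}. Hence this is an isomorphism. It follows that the critical discs form one orbit and that $H_B$ is irreducible. The dimensions follow from \eqref{dim}.
\end{proof}

Let $r$ be the common value of $r_B$ for the critical discs.

\begin{proof}[Proof of Theorem \ref{main2}]
Let $B$ be critical and $U:=\Ker\theta$. Let $\cX$ be the inverse image of $\cT_B$ in $\cU/U$. It is an unramified covering of $\cT_B$, and $(\Hc^{n-1}(\ol\cX)\otimes\Lambda)^J=H_B$. Hence (1) follows from Proposition \ref{coh}.

By \eqref{hyp}, $\sigma|_{I_F}$ is irreducible. Hence $L/F$ is totally ramified and $\tau|_{I_L}$ is irreducible. Let $n'$ be the prime-to-$p$ part of $n$. The leading term of $\omega$ is fixed by $I_L$ and has $n'$ conjugates under $I_F$. Thus $h_B=n/[L:F]$ is a power of $p$. By Clifford theory, $\tau|_{P_L}$ is irreducible.

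The group $P_L$ acts trivially on leading terms of elements of $\C$. Hence it fixes the symbols $\alpha^X$, stabilizes each $\wt B$, and fixes the reduced coordinates $\mu$. Therefore it acts on the cohomology of $\ol\cL\boxtimes\mathcal Q$ through the first factor. Comparing dimensions, we obtain
\begin{equation}\label{wild}
\Hc^1(\ol B,\ol\cL)\simeq\tau|_{P_L}.
\end{equation}
The pro-$p$ group $P_L$ acts on $\ol B\simeq\mathbb{A}^1$ through a group $V$ of translations. The kernel of $P_L\to V$ acts on \eqref{wild} by scalars. Hence $|V|\geq h_B^2$ by irreducibility, and Lemma \ref{big} applies to $\ol\cL$. The components of $\ol\cX$ are the cyclic coverings defined by $\ol\cL\boxtimes\mathcal Q$. Thus (2) follows from Lemmas \ref{big} and \ref{quad}.
\end{proof}

\begin{corollary}\label{prim}
Assume that $\sigma$ is primitive. Then $L=F$ and $r=m/(n+1)$. Assume also $p\neq2$, and let $V_R$ be the group of translations preserving $\cL_\psi(xR(x))$. Then $\deg R=n$. As a projective representation, $\sigma|_{P_F}$ is inflated along a surjection $P_F\to V_R$ from $\Hc^1(\mathbb{A}^1_\F,\cL_\psi(xR(x)))\subset\Hc^1(C_R,\ol{\mathbb{Q}}_\ell)$.
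\end{corollary}
\begin{proof}
We have $L=F$ by Proposition \ref{coh}. Hence there is one critical disc, and $h_B=n$. Then $\cD$ is connected and contains all roots of $f$, so $nt_0=n+m/2$. Now \eqref{radius} at $y=y_B$ reads $r=m-nr$. The rest follows from \eqref{wild} and $|V_R|=n^2$ (\cite{GV}).
\end{proof}

\begin{example}
Let $\sigma$ be Tsushima's representation $\tau_{\psi,R_0,m_0}$ with $n=\deg R_0>1$. In the notation of \cite{Ts}, we have $m=m_0(n+1)/d_{R_0}$. If $\sigma$ is primitive, then $r=m_0/d_{R_0}$. This is the first positive ramification break found in \cite{Ts}. For $m=1$ and $n=p^e$, the value $r=1/(p^e+1)$ agrees with the radius of the affinoid in \cite{IT1}.
\end{example}

\section{Frobenius elements and norms}\label{sec5}
In this section, $K/F$ is totally ramified of degree $dn$ with $d$ even, and $\gamma$ is a uniformizer of $K$. Thus $v(\gamma)=1/d$.

\subsection{A reciprocity law}
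Let $\varphi_K$ be the Frobenius of $\breve K/K$. We realize $S$ as
\[
S=\{\lambda\in\Hom_F(E,\breve K)\mid\varphi_K(\lambda)u=\gamma^d\lambda\}.
\]
By Lang's theorem, this is a $K$-form of the valued space $\Hom_F(E,\breve K)$. The set $\PP(S)$ consists of the $\breve K$-points of $\PP^{n-1}$ fixed by $W_K$. The valuation defines a metric on it, and balls of equal radius have equal measure. We put $\cT(K):=\cT\cap\PP(S)$.

We have $v(\lambda a)=v(\lambda)+v(a)$ for $a\in D$. We normalize $v(\lambda)=0$. The vectors $\gamma^i\lambda$ $(0\leq i<d)$ have distinct valuations modulo $\mathbb{Z}$, so they form an orthogonal $D$-basis. Let $P_\lambda(z)=z^d+\sum_{i<d}P_iz^i\in D[z]$ be the polynomial with $\lambda P_\lambda(\gamma)=0$. Then $v(P_i)\geq1$, $v(P_0)=1$ and $P_0=\Nm_\lambda(\gamma)$.

We give $z$ the valuation $1/d$. The identity $\lambda'(P_\lambda-P_{\lambda'})(\gamma)=(\lambda'-\lambda)P_\lambda(\gamma)$ and orthogonality show that, for $t>0$,
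\begin{equation}\label{lip}
\lambda'=\lambda+O(t)\ \Longrightarrow\ P_{\lambda'}=P_\lambda+O(1+t).
\end{equation}
We call $\lambda$ \emph{good} if $[u,P_\lambda]=O(2+m/2)$. Since $P_{\lambda u}=u^{-1}P_\lambda u$, every point of $\cT(K)$ is good by \eqref{lip}.

Let $\breve U^0$ and $\breve J$ be the analogues of $U^0$ and $J$ in $A\otimes\breve F$. For a uniformizer $\delta$ of $D$, Lang's theorem gives $\xi\in\breve U^0$ with
\begin{equation}\label{xi}
\varphi(\xi)=u\delta^{-1}\xi .
\end{equation}
Then $\xi^{-1}\delta\xi$ lies in $uU^0\subset G$. If $\delta\in\bJ_D$, we can take $\xi\in\breve J$, uniquely up to $J$. Then $\xi^{-1}\delta\xi\in\bJ$.

The proof of the next proposition combines the infinite products of \cite{Ki} and \cite{FF} with the Katz--Gabber extension argument \cite{Ka}.

\begin{proposition}\label{rec}
There exist a geometric Frobenius element $w\in W_K$ and an isometry $\lambda\mapsto\lambda^*$ of $\PP(S)$ with the following properties.
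\begin{itemize}
\item[{\rm (1)}] Let $\delta=\Nm_\lambda(\gamma)$, and let $\xi$ satisfy \eqref{xi}. Then there is $X\in\cM(\C)$ with $\per(X)=\lambda^*$ and $w*X=X\xi^{-1}\delta\xi$.
\item[{\rm (2)}] If $\lambda$ is good and $\xi\in\breve J$, we can take $X\in\cU$.
\item[{\rm (3)}] The set of good points equals $\cT(K)$, and $\lambda\mapsto\lambda^*$ maps it onto itself.
\end{itemize}
\end{proposition}
\begin{proof}
Choose $z\in\C^\flat$ with $z^\sharp=\gamma$, and $\zeta$ with $\zeta^{q-1}=z$. Let $\Pi$ be the quotient of the fundamental group of $\operatorname{Spec}\F_q[z^{-1}]$ in which the geometric fundamental group is replaced by its maximal pro-$p$ quotient. A non-trivial $\mathbb{Z}/p$-covering of $\mathbb{A}^1_\F$ is wildly ramified at infinity. Hence the inertia group of $\F_q((\zeta))$ surjects onto the geometric part of $\Pi$. We choose $w$ in the Weil group of $\F_q((\zeta))$ whose image in $\Pi$ is a geometric Frobenius element at the point $z^{-1}=0$. By tilting, $w$ is a geometric Frobenius element of $W_K$.

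We show (1). We identify $A\otimes\bB$ with $D\otimes\bB$. The actions of $\varphi$ and $w$ on the second factor of the latter are $\varphi_D$ and $w_D(X):=uw(X)u^{-1}$. Put $b(z):=P_\lambda(z)\delta^{-1}$, which has constant term $1$. We write $P:=P_\lambda([z])$ and $b:=b([z])$. The product
\[
X_+:=\cdots\varphi_D^2(b)\,\varphi_D(b)\,b
\]
converges in $D\otimes\bB$. It is fixed by $w_D$ and satisfies $\varphi_D(X_+)b=X_+$.

Let $\mathcal G$ be the connected pro-unipotent perfect group $1+\mathfrak p_D\otimes W_{\cO_F}(-)$ over $\F_q$. The equation
\begin{equation}\label{Y1}
\varphi_D(Y_1)=[z]^{-d}P\cdot\delta^{-1}Y_1\delta,\qquad Y_1\in\mathcal G,
\end{equation}
defines a pro-\'etale covering of the perfection of $\operatorname{Spec}\F_q[z^{-1}]$. Over $\F$, it is a Lang torsor under a pro-$p$ group. It has the rational point $Y_1=1$ above $z^{-1}=0$. By the choice of $w$, there is a solution $Y_1\in\mathcal G(\C^\flat)$ fixed by $w_D$.

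The element $Y:=[\zeta]^dY_1$ is fixed by $w_D$ and satisfies
\begin{equation}\label{Y}
\varphi_D(Y)=P\delta^{-1}Y\delta=bY\delta .
\end{equation}
Fix $j\geq1$. If $[\varepsilon]Y$ is integral modulo $\varpi^j$, then so is $[\varepsilon^{1/q}]Y$ by \eqref{Y}. Hence $Y\in\cO_D\otimes\mathbf A$.

We put $X:=X_+Y\xi$. By $\varphi_D(\xi)=\delta^{-1}\xi u$, we have $\varphi_D(X)=Xu$, that is, $\varphi(X)=uX$. Clearly $\det X\neq0$. The form
\[
\lambda^*:=\lambda\,b(\gamma^q)^{-1}b(\gamma^{q^2})^{-1}\cdots\in S
\]
kills $\vartheta(X)$, because $\lambda b(\gamma)=0$. Hence $X\in\cM(\C)$ and $\per(X)=\lambda^*$. Since $w_D(\xi)=\delta\xi u^{-1}$, we obtain
\[
w*X=w_D(X)u=X_+Y\delta\xi=X\xi^{-1}\delta\xi .
\]
For $j\geq1$, the substitution $z=\gamma^{q^j}$ strictly raises the valuation of a polynomial without constant term. Hence $\lambda^*=\lambda+O(0+)$. If $\lambda'=\lambda+O(t)$, then $\lambda'^*-\lambda^*=\lambda'-\lambda+O(t+)$ by \eqref{lip}. Thus $\lambda\mapsto\lambda^*$ is an isometry.

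We show (2). We have $\delta\in\bJ_D$. The element $[z]^{-d}P$ lies in the subgroup of $\mathcal G$ defined by $[u,Y_1]\in\mathfrak p_D^{1+\lceil m/2\rceil}\otimes W_{\cO_F}(-)$. This subgroup is connected by \eqref{comm}, and is normalized by $\delta$. We solve \eqref{Y1} in it. Then $\|Y\|_c\geq0$ for all $c$.

Since $\lambda$ is good, $\|P\|_c\geq\min\{c,1\}$. By \eqref{Y}, we have $\|Y\|_{qc}\geq c+\|Y\|_c$ for $c\leq1$. Hence $\|Y\|_1\geq q^{-1}+q^{-2}+\cdots=\nu$. We also have $\|\varphi_D^j(b)\|_1=\|b\|_{q^j}\geq0$. Thus $\|X\|_1\geq\nu$.

The leading term of $X_+$ is that of $1+[z]^d\delta^{-1}$, so $v(\det X_+)=0$. Moreover, $\det Y\equiv[\zeta]^{dn}\bmod\varpi$ gives $v(\det Y)\leq n\nu$. Hence $v(\det X)=n\nu$ and $X\in\cU$.

We show (3). By (2), the isometry maps the compact set of good points into its subset $\cT(K)$. An isometry of a compact metric space into itself is surjective.
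\end{proof}

\subsection{Restriction of the integral to the tube}
For a uniformizer $\delta$ of $D$, we put $\Theta(\delta):=\Tr\Lambda(\xi^{-1}\delta\xi)$ if $\delta\in\bJ_D$, where $\xi\in\breve J$ satisfies \eqref{xi}. We put $\Theta(\delta):=0$ otherwise. This function is invariant under conjugation by $\bJ_D$.

\begin{lemma}\label{mackey}
Let $\delta$ be a uniformizer of $D$.
\begin{itemize}
\item[{\rm (1)}] For $x=O(m/2+)$ in $D$, we have $\Theta(\delta(1+x))=\Theta(\delta)\psi_F(\tr\beta x)$.
\item[{\rm (2)}] We have $\Tr\rho(\delta)=(-1)^{n-1}\sum_{a\in D^\times/\bJ_D}\Theta(a^{-1}\delta a)$.
\end{itemize}
\end{lemma}
\begin{proof}
Put $g:=\xi^{-1}\delta\xi$. We show (1). We may assume $\delta\in\bJ_D$ and $\xi\in\breve J$. For $\delta(1+x)$, the equation \eqref{xi} has a solution $(1+\eta)\xi$ with $\eta=O(m/2+)$. This replaces $g$ by
\[
g\,\xi^{-1}\bigl(1+x+\eta-\delta^{-1}\eta\delta+O(m+)\bigr)\xi .
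\]
Conjugation by $\delta$ or $\xi$ changes $\beta$ by $O(-m/2)$. Hence the claim follows from \eqref{theta}.

We show (2). Both sides are locally constant, so we may assume that $\delta$ is separable. Then $(-1)^{n-1}\Tr\rho(\delta)$ is the value of the character of $\pi$ at $g$. By the Mackey formula \cite[Appendix]{BH1}, this is the sum of $\Tr\Lambda(h^{-1}gh)$ over the $h\in G/\bJ$ with $h^{-1}gh\in\bJ$. The element $g$ normalizes only one Iwahori subgroup, so we may take $h\in U^0/J$.

For such an $h$, the coset $\xi h\breve J$ is stable under $\varphi_D$. By Lang's theorem, it contains some $a\in\cO_D^\times$. Then $a^{-1}\delta a\in\bJ_D$, and $a^{-1}\xi h\in\breve J$ solves \eqref{xi} for $a^{-1}\delta a$. Hence $\Theta(a^{-1}\delta a)=\Tr\Lambda(h^{-1}gh)$. Conversely, let $a\in\cO_D^\times$ satisfy $a^{-1}\delta a\in\bJ_D$, with solution $\xi_a\in\breve J$. Then $h:=\xi^{-1}a\xi_a$ lies in $U^0$ and $h^{-1}gh\in\bJ$. These constructions are inverse to each other on cosets.
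\end{proof}

\begin{lemma}\label{vanish}
The integral of $\Theta(\Nm_\lambda(\gamma))$ over $\PP(S)\setminus\cT(K)$ is zero.
\end{lemma}
\begin{proof}
Let $\lambda\notin\cT(K)$ and $P:=P_\lambda$. It suffices to consider the ball of all $\lambda+\dot\lambda$ with $\dot\lambda=O(m/2+)$. If $P_0\notin\bJ_D$, the integrand vanishes on it by \eqref{lip}. We assume $P_0\in\bJ_D$.

Put $\dot P:=P_{\lambda+\dot\lambda}-P$. By \eqref{lip}, we have $\dot\lambda P(\gamma)+\lambda\dot P(\gamma)=O(1+m+)$. This determines $\dot P$ modulo $O(1+m+)$ as an additive function of $\dot\lambda$. By Lemma \ref{mackey}(1), the integrand is a constant multiple of the character
\[
\dot\lambda\mapsto\psi_F\bigl(\tr\beta P_0^{-1}\dot P_0\bigr).
\]
We show that this character is non-trivial.

By Proposition \ref{rec}(3), $\lambda$ is not good. By \eqref{comm}, there is a least $j\geq1$ with $v([\beta,P_j])<1-m/2-j/d$. Let $c\in D$ be the coefficient of $z^j$ in the power series $P\beta P^{-1}=\beta+[P,\beta]P^{-1}$. By the minimality of $j$,
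\[
v(c)=v([\beta,P_j])-1<-m/2-j/d .
\]
Choose $x\in D$ with $v(x)\geq-v(c)$ and $\psi_F(\tr xc)\neq1$. Then $\dot\lambda:=\gamma^{-j}\lambda x$ is $O(m/2+)$.

Let $a(z)$ be the polar part of $z^{-j}P^{-1}xP$ at $z=0$. Then $P':=Pa-z^{-j}xP$ is a polynomial of degree $<d$, and $\lambda P'(\gamma)=-\dot\lambda P(\gamma)$. Hence $\dot P=P'+O(1+m+)$. The element $-P_0^{-1}P'(0)$ is the coefficient of $z^j$ in $P^{-1}xP$. Thus the character takes the value $\psi_F(-\tr xc)\neq1$ at $\dot\lambda$.
\end{proof}

\subsection{Proof of the norm formula}
\begin{proof}[Proof of Theorem \ref{main1}]
We take a finite Galois extension $M/F$ with the following properties: $\sigma$ is trivial on $I_M$; the field $M$ contains a center of each critical disc; and $v(M^\times)$ contains $1/2$, $r$ and the radii of the components of $\cD$. Let $M\subset KF^{\rm ur}$. Then $d$ is even. All geometric Frobenius elements of $W_K$ have the same image under $\sigma$, so we may take $w$ as in Proposition \ref{rec}.

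The measure $d\lambda$ is invariant under $D^\times$, and $\Nm_{\lambda a}(\gamma)=a^{-1}\Nm_\lambda(\gamma)a$. For $\lambda\in\cT(K)$, Proposition \ref{rec} gives $\Theta(\Nm_\lambda(\gamma))=\Tr(w;\cV_{\lambda^*})$. The isometry $\lambda\mapsto\lambda^*$ preserves $\cT(K)$ and the measure. By Lemmas \ref{mackey}(2) and \ref{vanish}, we obtain
\begin{equation}\label{first}
\int_{\PP(S)}\Tr\rho(\Nm_\lambda(\gamma))\,d\lambda=(-1)^{n-1}[D^\times:\bJ_D]\int_{\cT(K)}\Tr(w;\cV_\lambda)\,d\lambda .
\end{equation}

Suppose that $\cT_B$ meets $\cT(K)$, or that it is critical and stable under $w$. Then $B$ has a center in $\breve K$, and $r_B\in v(K^\times)$ by \eqref{radius}. Hence $\cT_B$ is a $W_K$-stable polydisc over $\breve K$ with radii in $v(K^\times)$. Its smooth model therefore descends to $\cO_K$.

The functions $\lambda(u^i)/\gamma^{di}$ $(1\leq i<n)$ are integral affine coordinates on $\PP^{n-1}$. By \eqref{tube}, a unipotent triangular change of these coordinates takes $\cT_B$ to a polydisc of radii $r_B,m/2,\dots,m/2$. Hence each fiber of $\cT_B(K)\to\ol\cT_B(\F_q)$ has measure
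\[
\frac{q-1}{q^n-1}\,q^{-d\left(r_B+\frac{(n-2)m}2\right)}.
\]
Since $\cV$ is unramified on $\cT_B$, the element $w$ makes $\ol\cV$ a Weil sheaf on $\ol\cT_B$. The number $\Tr(w;\cV_\lambda)$ is its Frobenius trace at the reduction of $\lambda$. By the Grothendieck trace formula, these traces add up to $(-1)^{n-1}\Tr(w;H_B)$ over $\ol\cT_B(\F_q)$. This is zero unless $B$ is critical.

We sum over $B$. By Proposition \ref{coh},
\[
\int_{\cT(K)}\Tr(w;\cV_\lambda)\,d\lambda=(-1)^{n-1}\frac{q-1}{q^n-1}\,q^{\frac{n-1}2-d\left(r+\frac{(n-2)m}2\right)}\dim\Lambda\cdot\Tr\sigma(w).
\]
Together with \eqref{first} and \eqref{dim}, this gives the formula. The last assertion is contained in Corollary \ref{prim}.
\end{proof}

\end{document}
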